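\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{ques}[theo]{Question}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\lam}{\lambda}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Asymptotic GIT compactifications of moduli of Fano manifolds}
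\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimensions in which asymptotic Chow stability compactifies the moduli of K\"ahler--Einstein Fano manifolds. For Del Pezzo surfaces the Chow quotients stabilize. The result is the K-moduli space in degree at least two, and a small modification of it in degree one. In every dimension $n\geq3$ there is a family of K\"ahler--Einstein Fano manifolds with no asymptotically Chow semistable limit.
\end{abstract}
\maketitle

\section{Introduction}

The GIT construction of the moduli space of stable curves \cite{Mum} has a remarkable feature: the Chow semistable limits of pluricanonical curves do not depend on the exponent once it is large. In higher dimension, the theorems of Gieseker \cite{Gie} and Donaldson \cite{Don} provide many asymptotically Chow stable manifolds. However, Wang and Xu \cite{WX} showed that limits of canonically polarized manifolds need not stabilize.

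K\"ahler--Einstein Fano manifolds have a projective compactification by K-polystable varieties, the K-moduli space \cite{OSS,LWX1,Xu}. Lee, Li, Sturm and Wang \cite{LLSW} asked whether asymptotic GIT recovers it, at least in small dimension. They decided the Chow stability of four singular toric surfaces in K-moduli, and one of the four is unstable. As they observe in \cite[Remark 5.5]{LLSW}, neither this surface nor the sevenfold of \cite{OSY} excludes an asymptotic GIT compactification, because a strictly K-semistable limit could take its place. This leaves the following problem. We call $(X,L)$ {\em asymptotically Chow semistable} if $(X,kL)$ is Chow semistable for all sufficiently large and divisible $k$.

\begin{ques}\label{Q}
Does every family of K\"ahler--Einstein Fano $n$-folds over a punctured curve have an asymptotically Chow semistable limit after a finite base change? If so, is the resulting moduli space the K-moduli space?
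\end{ques}

We answer this for every $n$. Let $\cK$ be the class of K-semistable $\QQ$-Gorenstein smoothable Del Pezzo surfaces over $\CC$, and let $M_d$ be their K-moduli space in degree $d$. Call $X\in\cK$ {\em mild} if it has only Du Val and $\frac14(1,1)$ singularities. Two K-polystable members are not mild \cite{OSS}, both of degree one:
\begin{enumerate}
\item $X^T=\PP^2/(\ZZ/9\ZZ)$, with one $A_8$ point and two $\frac19(1,2)$ points, which is the unstable surface of \cite{LLSW};
\item $X^e=\{w^2=z^2x^2+zy^4\}\subset\PP(1,1,2,3)$, with one $A_7$ point and one $\frac18(1,3)$ point.
\end{enumerate}
Let $Z_{d,k}$ be the normalization of the closure, in the Chow variety, of the locus of smooth Del Pezzo surfaces of degree $d$ embedded by $|-kK|$.

\begin{theo}\label{main}
There is a $k_0$ such that the following holds for $1\le d\le4$ and all $k\geq k_0$ divisible by $6$.
\begin{enumerate}
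\item The semistable points of $Z_{d,k}$ are exactly the mild surfaces in $\cK$ of degree $d$, embedded by $|-kK|$. The GIT quotient $M_d^\circ$ of $Z_{d,k}$ is independent of $k$.
\item For $d\geq2$ we have $M_d^\circ=M_d$.
\item There is a morphism $M_1^\circ\to M_1$ which contracts a rational curve to $[X^e]$ and is an isomorphism elsewhere. The point over $[X^T]$ is a surface whose only singularity is $A_8$. The surfaces over $[X^e]$ and $[X^T]$ are Chow stable but not K-polystable.
\end{enumerate}
In every degree, each family of smooth K\"ahler--Einstein Del Pezzo surfaces over a punctured curve has an asymptotically Chow semistable limit after a finite base change.
\end{theo}

So the replacement envisaged in \cite{LLSW} does take place on surfaces. The contracted curve parametrizes the surfaces $w^2=z^2x^2+zy^4+a_1z^3+a_2z^2y^2$ with $(a_1,a_2)\ne0$, which appear in \cite{OSS} as surfaces without K\"ahler--Einstein metrics. In higher dimension there may be no replacement.

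\begin{theo}\label{high}
For every $n\geq3$ there is a family of smooth K\"ahler--Einstein Fano $n$-folds over a punctured curve which has no asymptotically Chow semistable limit after any finite base change. Its members are double covers of $\PP^n$ branched in degree $2n$.
\end{theo}

Most of the work goes into Theorem \ref{key}, which bounds the Chow weight of an arbitrary filtration from below by its Ding invariant, uniformly over $\cK$. The use of moving parts to estimate Chow weights goes back to \cite{Mum,Gie}. The closest recent work is Z.~Li's proof of asymptotic Chow stability for K3 surfaces with Du Val singularities \cite{Li}, which develops an approach of Morrison. Like ours, it uses Clifford's theorem and convex combinations of moving parts. For Del Pezzo surfaces the second term of Riemann--Roch has the unfavorable sign, and strictly K-semistable surfaces force us to compensate for it with the sharp constant. At non-Gorenstein points we use a local form of the trapezoid estimate of \cite{LLSW}. Theorem \ref{high} follows the strategy of \cite{WX} and rests on Mumford's multiplicity bound, which Odaka \cite{Oda} used to find unstable K\"ahler--Einstein orbifolds.

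Section two collects the facts we need about Chow weights. In section three we state the key estimate and deduce Theorem \ref{main}. The estimate is proved in section four, and Theorem \ref{high} in section five.

\section{Basics on Chow weights and K-stability}

\subsection{Surfaces and filtrations}
We refer to \cite{Xu} for the general theory. The class $\cK$ is bounded. Its moduli stack $\cM_d$ in degree $d$ is smooth of dimension $10-2d$ \cite{HP} and has good moduli space $M_d$. The singularities of $X\in\cK$ are T-singularities whose local groups have order at most $9/d$ \cite{Liu}. They are therefore Du Val, $\frac14(1,1)$, $\frac18(1,3)$ or $\frac19(1,2)$, and the last three have resolution chains $[4]$, $[3,3]$ and $[5,2]$.

For a divisorial valuation $v$ let $A(v)$, $S(v)$ and $T(v)$ be its log discrepancy, expected vanishing order and pseudoeffective threshold with respect to $-K_X$. Write $A_E=A(\ord_E)$. For $X\in\cK$ we have
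\begin{equation}\label{AST}
S(v)\le A(v),\qquad \tfrac32S(v)\le T(v)\le 3S(v),\qquad A_E\geq\tfrac13 .
\end{equation}
Call $v$ {\em null} if $A(v)=S(v)$. A null valuation induces a special degeneration $X_v\in\cK$ which is S-equivalent to $X$. If $X$ is K-polystable, a multiple of $v$ comes from a one-parameter subgroup of $\aut(X)$ \cite{BX,LWX2}.

In sections two to four, $X\in\cK$, $d=K_X^2$, and $k$ is a large multiple of $6$. Put
\[
L=-kK_X,\qquad R_q=H^0(X,qL),\qquad N=\dim R_1=\tfrac12L^2+\tfrac12kd+1 .
\]
The letters $c,C$ denote positive absolute constants, which may change from line to line. By boundedness we may assume that $L$ is very ample and that $R_1$ generates $\bigoplus R_q$.

A {\em filtration} is a function $\chi:R_1\setminus0\to\QQ$ such that each $F^\lam=\{\chi\geq\lam\}\cup0$ is a subspace. Let $\chi_{\max}$ and $\bar\chi$ be the maximum and the mean of its $N$ weights. Let $F^\lam R_q$ be spanned by the products of total weight at least $\lam$, and let $S(\chi)$ be the limit of $q^{-1}$ times the mean weight on $R_q$. The {\em Chow weight} is
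\[
\Ch(\chi)=S(\chi)-\bar\chi .
\]
By \cite[Theorem 2.9]{Mum}, $(X,L)$ is Chow semistable (resp.\ stable) if and only if $\Ch(\chi)\geq0$ (resp.\ $>0$) for all nonconstant $\chi$. A divisorial valuation gives the filtration $\chi_v=v/k$. If $v$ is null, then $S(\chi_v)=S(v)$.

\begin{lemm}\label{face}
Let $v$ be null. Diagonalize $\chi$ and $\chi_v$ in a common basis, and regard $\psi=\chi-\chi_v$ as a filtration for $X_v$. Then $\Ch_X(\chi)\geq\Ch_X(\chi_v)+\Ch_{X_v}(\psi)$.
\end{lemm}
\begin{proof}
On diagonal filtrations, $\Ch_X$ is the support function of the normalized weight polytope of the Chow form. The polytope of $X_v$ is the face on which $\chi_v$ is maximal.
\end{proof}

\subsection{Moving parts}
Suppose $\chi_{\max}=0$. Let $Y\to X$ be a log resolution of the base ideals of all the $F^\lam$. We suppress pull-backs, and $E$ runs over all prime divisors of $Y$. For $\lam\le0$ write the moving part of $F^\lam$ as $M_\lam=L-\sum m_E(\lam)E$. Let $b_E$ be the greatest convex minorant of $m_E$ on $(-\infty,0]$. It is nondecreasing and piecewise linear, and it vanishes exactly where $m_E$ does. Put
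\[
P_\lam=L-\sum b_E(\lam)E,\qquad h(\lam)=\dim F^\lam,\qquad
\Sigma(\lam)=\sum_{m_E(\lam)>0}E\cdot M_\lam .
\]
Integrals without limits are taken over $\lam\in(-\infty,0]$. The next two lemmas hold for any very ample line bundle on a normal surface.

\begin{lemm}\label{chord}
After blowing up $Y$, every $P_\lam$ is nef and compatible with further pull-back. For rational $\lam<0$ it is semiample, and $\dim F^{q\lam}R_q=\frac12P_\lam^2q^2+o(q^2)$. In particular $S(\chi)=-\int(1-P_\lam^2/L^2)$.
\end{lemm}
\begin{proof}
The divisor $P_\lam$ is the coefficientwise maximum of the nef divisors $tM_\alpha+(1-t)M_\beta$ with $t\alpha+(1-t)\beta=\lam$, which we call chords. At a node $E\cap E'$, the least order of a chord along a monomial valuation is the support function of a slice of a fixed rational polyhedron. It is thus linear on the cones of a rational fan independent of $\lam$. After the corresponding toric blow-ups, $P_\lam$ agrees near each point with a single chord.

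This gives nefness and compatibility. It also shows that $F^{q\lam}R_q$ is a free subsystem of $|qP_\lam|$ for divisible $q$. For $\lam<0$ and large $q$ this subsystem contains $(F^0)^{q-1}R_1$, so it is birational. The volume formula follows.
\end{proof}

\begin{lemm}\label{half}
$\int(P_\lam^2-M_\lam^2)\geq\frac12\int\Sigma$.
\end{lemm}
\begin{proof}
We have $P_\lam^2-M_\lam^2\geq\sum(m_E-b_E)\,E\cdot M_\lam$. Fix $E$ and an integer $j\geq1$, and consider the interval where $j-1<b_E\le j$. On the part where $m_E>j$ we have $m_E-b_E\geq1$. The rest is an initial subinterval on which $m_E=j$, so there $E\cdot M_\lam$ is nonnegative and nonincreasing. The function $j-b_E$ is concave, nonnegative and starts at $1$. Hence its mean on every initial subinterval is at least $\frac12$, and Abel summation gives the claim.
\end{proof}

Let $Y_0$ be the minimal resolution of $X$. The divisors with $A_E<1$ are the curves of $Y_0$ over the non-Du Val points. For $M\le L$ let $m(M)$ be the sum of their coefficients in $L-M$.

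\begin{lemm}\label{cliff}
Let $M\le L$ be base point free on $Y$. Then
\begin{equation}\label{crude}
-K_Y\cdot M\le -K_{Y_0}\cdot M\le kd+5m(M)\le Ck,\qquad 2h^0(M)\le M^2+Ck .
\end{equation}
If $M^2>0$, then
\begin{equation}\label{clifford}
2h^0(M)\le M^2+2+\max\{-K_Y\cdot M,\,2\}.
\end{equation}
\end{lemm}
\begin{proof}
The first chain follows from $-K_{Y_0}=L/k+\sum(1-A_E)E$, from $E^2\geq-5$ for the exceptional curves of $Y_0$, and from \eqref{AST}. For \eqref{clifford}, restrict $M$ to a smooth irreducible member of $|M|$. Apply Riemann--Roch if the restriction is nonspecial, and Clifford's theorem otherwise. If $M^2=0$, then $M$ is trivial or composed with a pencil, and $h^0(M)\le Ck$.
\end{proof}

\begin{lemm}\label{small}
Let $L'\le L$ be nef with $L'^2\geq\frac12L^2$. Let $B\geq0$ with $L'-B$ nef, and put $e=L'^2-(L'-B)^2$. Then $\ord_EB\le C\sqrt e\,A_E$ for every $E$.
\end{lemm}
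\begin{proof}
We have $L'\cdot B\le e$ and $-B^2\le e$. It follows that $L'-sB$ is big whenever $s>0$ and $9s^2e\le L'^2$. Then $L-sB$ is big, so $s\,\ord_EB\le3kA_E$ by \eqref{AST}.
\end{proof}

We use the Hodge index norm $\|Z\|^2=2(L\cdot Z)^2/L^2-Z^2$, for which $|Z\cdot Z'|\le\|Z\|\|Z'\|$. If $M\le P\le L$ are nef and $P^2\geq\gamma L^2$, then
\begin{equation}\label{hodge}
\|P-M\|^2\le C_\gamma(P^2-M^2).
\end{equation}
Indeed, $P\cdot(P-M)$ and $-(P-M)^2$ are at most $P^2-M^2$, and the norms defined by $P$ and by $L$ are comparable in terms of $\gamma$.

\subsection{The Ding invariant}
Let $\mu$ be the largest $\lam\le0$ such that $b_E(\lam)\le kA_E$ for all $E$. This is the log canonical slope of $\chi$. Put
\[
\bD(\chi)=\mu-S(\chi),\qquad \bJ(\chi)=\chi_{\max}-S(\chi).
\]
The definitions extend by translation to any value of $\chi_{\max}$. Adding a general $\QQ$-member of $P_\mu$ to $\sum b_E(\mu)E$ and dividing by $k$, we get $\Gamma\sim_\QQ-K_X$ such that
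\begin{equation}\label{compl}
(X,\Gamma)\text{ is lc},\qquad \ord_E\Gamma\geq b_E(\mu)/k\ \text{ for all }E.
\end{equation}
The following fact is standard.

\begin{lemm}\label{val}
If $\mu<\chi_{\max}$, there is a divisorial lc place $v$ of $(X,\Gamma)$ with $\chi\le\chi_v+\mu-A(v)$, and hence $\bD(\chi)\geq A(v)-S(v)$. In all cases $\bD(\chi)\geq0$.
\end{lemm}
\begin{proof}
Choose $E$ with $b_E(\mu)=kA_E$, and let $b'>0$ be the right derivative of $b_E$ at $\mu$. A section in $F^\lam$ has order at least $kA_E+b'(\lam-\mu)$ along $E$. Take $v=(k/b')\ord_E$.
\end{proof}

\section{$\dim=2$.}

Our {\bf key estimate} is the following.

\begin{theo}\label{key}
For every $\ep>0$ there is a $k_0$ such that
\[
2k\,\Ch(\chi)\geq\bD(\chi)-\ep\,\bJ(\chi)
\]
for all $X\in\cK$, all $k\geq k_0$ divisible by $6$, and all filtrations $\chi$.
\end{theo}

We assume it in this section. It will force a destabilizing filtration to be close to a null valuation, so we first compute the Chow weights of null valuations.

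\subsection{Null valuations}
By \cite{KK}, a log Del Pezzo surface of index two and degree at most two is a sextic in $\PP(1,1,2,3)$, a quartic in $\PP(1,1,1,2)$ or an octic in $\PP(1,1,4,4)$. Its equation has the form
\begin{equation}\label{eqs}
w^2=z^2q(x,y)+zf_4+f_6,\qquad zq(x_0,x_1,x_2)=f_4,\qquad q(z_0,z_1)=f_8,
\end{equation}
respectively, where $q$ is a quadratic form and the $f_i$ are forms in the variables of degree one. If the surface is mild, then $q$ is nondegenerate.

\begin{lemm}\label{char}
If $X\in\cK$ is mild, every one-parameter subgroup of $\aut(X)$ has Chow weight zero.
\end{lemm}
\begin{proof}
Suppose $X$ is Gorenstein. The total weight $w(k)$ on $H^0(-kK_X)$ is a polynomial of degree at most three with $w(0)=0$. Serre duality gives $w(-1-k)=-w(k)$. Thus $w(k)$ is a multiple of $k(k+1)(2k+1)$, and it is zero because the Futaki invariant vanishes.

Otherwise choose eigencoordinates in \eqref{eqs}. Let $c_j$ be the sum of the weights of the generators of degree $j$, minus the weight of the relation if it has degree $j$. The total weights have generating function $H(t)\sum c_jt^j/(1-t^j)$, where $H$ is the Hilbert series. Normalize the linearization by $\sum c_j/j=0$. Expanding at $t=1$, the vanishing of the Futaki invariant reads $\sum c_j=0$. Since $q$ is nondegenerate, we also have, respectively,
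\[
-c_6=2c_3=c_1+2c_2,\qquad -c_4=\tfrac23c_1+c_2,\qquad -c_8=c_4 .
\]
In each case these equations force all the $c_j$ to vanish.
\end{proof}

Let us recall why $X^T$ and $X^e$ are the only K-polystable surfaces in $\cK$ that are not mild. A $\frac19(1,2)$ point forces $X\cong X^T$, by the equality case of the volume bound in \cite{Liu}. A surface of index two with a $\frac18(1,3)$ point is a sextic \eqref{eqs} with $q=x^2$ and $f_4(0,1)\neq0$. The weights $\xi_e=(1,0,-2,-1)$ on $(x,y,z,w)$ degenerate it to $X^e$. The total weight on $H^0(X^e,-kK)$ is $0,1,2,3$ for $k=0,2,4,6$, so it equals $k/2$ for all even $k$. The Futaki invariant is therefore zero, and polystability gives $X\cong X^e$.

We call the S-equivalence classes of $X^T$ and $X^e$ {\em exceptional}. Mildness is an open condition, so every other class consists of mild surfaces.

\begin{prop}\label{local}
Let $X\in\cK$, and let $v$ be any null valuation on $X$.
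\begin{enumerate}
\item If the class of $X$ is not exceptional, then $\Ch(\chi_v)=0$. In all cases $|\Ch(\chi_v)|\le CA(v)/N$.
\item If $X$ is mild and its class is exceptional, then $\Ch(\chi_v)\geq cA(v)/N$.
\item If $X$ is not mild, then $(X,L)$ is Chow unstable.
\item The open substack $\cM_d^\circ\subset\cM_d$ of mild surfaces has a good moduli space, proper over $M_d$. The map to $M_d$ is an isomorphism away from $[X^e]$, and its fiber over $[X^e]$ is a rational curve.
\end{enumerate}
\end{prop}
\begin{proof}
Lemma \ref{char}, applied to $X_v$, handles the non-exceptional classes. Let $X_0$ be $X^e$ or $X^T$, with Du Val point $p_0$ and remaining singular points $p_j$, $j\geq1$. Put $G=\aut(X_0)$. Then $G^0$ is a torus of rank one or two, respectively. The surjection
\[
\Def(X_0)\to\textstyle\bigoplus_j\Def(p_j)
\]
of $\QQ$-Gorenstein deformation spaces \cite{HP} is an isomorphism. Indeed the source has dimension $8+\dim G$, and the target has dimension $7+2$ or $8+1+1$. By \cite{AHR}, \'etale locally over $M_1$ the stack $\cM_1$ is $[\Def(X_0)/G]$.

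Write $p_j$ equivariantly as $\{u_1u_2=t^m\}/\mu_r$, and let $\alpha_j$ be the character of $G^0$ on $t$. For $X^e$ we have $\langle\alpha_0,\xi_e\rangle=-1$ and $\langle\alpha_1,\xi_e\rangle=1$. For $X^T$, with coordinates $z_i$ on $\PP^2$, the function $t$ at $p_j$ is $z_0z_1z_2/z_j^3$. In both cases the $\alpha_j$ span the rational characters, and their only relation is $\sum\alpha_j=0$.

The deformations of $p_j$ add lower powers of $t$ to the equation, so their weights all lie on one ray in $\QQ\alpha_j$. Hence the class of $X_0$ consists of the points $y=(y_j)$ with some $y_j=0$. The singularity $p_j$ persists exactly when $y_j=0$. So $y$ is mild exactly when $y_j\neq0$ for all $j\geq1$.

The equations of a filtered ring are those of its associated graded ring plus terms of higher weight. Thus the null valuations on the surface $y$ correspond to the nonzero rational cocharacters $\xi$ with
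\begin{equation}\label{cone}
\langle\alpha_j,\xi\rangle\le0\quad\text{whenever }y_j\ne0 .
\end{equation}
Their weights can be computed on $X_0$. In particular $A(v)=S(v)$ is comparable to $|\xi|$, and
\[
\Ch(\chi_v)=\gamma\,\langle\alpha_0,\xi\rangle/N .
\]
For $X^e$ the computation above gives $\gamma=\frac12$. For $X^T$ we have $\gamma=\frac23$ by \cite[Proposition 5.3]{LLSW}. In the coordinates used there, $\alpha_0=(1,1)$ and the lattice points of the polytope of $-3mK$ have sum $-2m(1,1)$. This proves (1).

If $y$ is mild, then \eqref{cone} and $\sum\alpha_j=0$ give $\langle\alpha_0,\xi\rangle\geq c|\xi|$, which is (2). If $y_j=0$ for some $j\geq1$, choose $\xi$ negative on every $\alpha_i$ with $i\ne j$. This proves (3).

Finally, the mild locus in $\Def(X_0)$ is the GIT semistable locus for a suitable nonzero multiple of the $G$-invariant character $\alpha_0$. Its quotient is projective over $\Def(X_0)/\!/G$. These local quotients glue, by uniqueness of good moduli spaces. The fiber over the origin is the quotient of $\{y_0=0,\ y_j\ne0\text{ for }j\geq1\}$. It is a rational curve for $X^e$ and a single point for $X^T$. Since $M_1$ is normal, (4) follows.
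\end{proof}

\subsection{Destabilizing filtrations}
The next lemma uses the method of bounded complements of \cite{BLX}.

\begin{lemm}\label{gap}
For every $\ep'>0$ there is an $\ep>0$ with the following property. Let $X\in\cK$, and let $v$ be a divisorial lc place of a $\QQ$-complement with $A(v)-S(v)\le\ep A(v)$. Then there is a null valuation $v'$ with $A(v')=A(v)$ and $|v(D)-v'(D)|\le\ep'A(v)$ for all effective $D\sim_\QQ-K_X$.
\end{lemm}
\begin{proof}
We use three results of \cite{BLX}: $v$ is an lc place of a complement of bounded index; $S$ is continuous on the dual complex of lc places; and $A$ and $S$ on this complex are constant in a family of complements with a fiberwise log resolution. After stratifying, we have finitely many compact graphs $\{A=1\}$, each carrying a continuous function $A-S\geq0$.

By compactness, if $\ep$ is small then $v/A(v)$ is close to a zero of $A-S$. Rational points are dense in the zero set. Indeed, a zero has a finitely generated graded ring, so $S$ is linear near it on its rational envelope \cite{LXZ}. We can therefore take $v'$ divisorial and close to $v$.

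It remains to see that $v\mapsto v(D)$ is uniformly Lipschitz. On the edge of a node $E\cap E'$, write the pull-back of $D$ as $aE+a'E'+D'$. The numbers $a,a'$ are bounded by \eqref{AST}, hence so are $D'\cdot E$ and $D'\cdot E'$. These four numbers bound the vertices of the Newton polygon of $D$ at the node.
\end{proof}

Put $j(\chi)=\chi_{\max}-\bar\chi$. It is positive unless $\chi$ is constant.

\begin{prop}\label{descent}
Let $\ep'>0$ and let $k$ be large in terms of $\ep'$. If $\chi$ is nonconstant and $\Ch_X(\chi)\le0$, there is a null valuation $v'$ such that
\[
c\,j(\chi)\le A(v')\le C\,j(\chi),\qquad j(\psi)\le\ep'j(\chi),
\]
where $\psi=\chi-\chi_{v'}$ is as in Lemma \ref{face}.
\end{prop}
\begin{proof}
Write $\bD,\bJ,j$ for the values at $\chi$, and apply Theorem \ref{key} with $\ep\ll\ep'$. Since $\bD\geq0$ and $\bJ=j-\Ch(\chi)$, we get $j\le\bJ\le2j$ and $\bD\le\ep\bJ$. In particular $\mu<\chi_{\max}$. Take $v$ from Lemma \ref{val} and translate $\chi$ so that $\mu=A(v)$. Then $\chi\le\chi_v$ and $S(\chi)=A(v)-\bD$. From $\chi_{\max}\le3A(v)$ we obtain $\bJ\le3A(v)$, and so
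\[
A(v)-S(v)\le\bD\le3\ep A(v).
\]

Next, $\vol(-K_X-tv)\geq d\,(1-t/T(v))^2$ for $0\le t\le T(v)$. If we had $\chi_{\max}\le\frac56T(v)$, this would give $\bD\geq S(v)-S(\chi)\geq T(v)/648$, which is impossible for small $\ep$. Hence $\chi_{\max}\geq\frac54S(v)$, and $\bJ\geq\frac14S(v)\geq\frac18A(v)$.

Take $v'$ from Lemma \ref{gap}. Then $\psi_{\max}\le\ep'A(v)$, and Proposition \ref{local} gives
\[
\bar\psi=S(\chi)-S(v')-\Ch(\chi)+\Ch(\chi_{v'})\geq-\bD-CA(v)/N .
\]
Thus $j(\psi)\le C\ep'j$, and we may rescale $\ep'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a small absolute $\ep'$ and take $k$ as in Proposition \ref{descent}. For a given S-equivalence class, let $\rho\geq0$ be the least number such that $\Ch\geq-\rho j$ for all filtrations on all its members. It is finite, because $S(\chi)$ is at least the smallest weight. If $\chi$ is nonconstant and $\Ch(\chi)\le0$, then Lemma \ref{face} gives
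\begin{equation}\label{rec}
\Ch(\chi)\geq\Ch(\chi_{v'})-\rho\,\ep'j(\chi).
\end{equation}

In a non-exceptional class this yields $\rho\le\ep'\rho$, so all members are Chow semistable. In an exceptional class it yields $\rho\le C/N+\ep'\rho$, so $\rho\le2C/N$. For a mild member of such a class, \eqref{rec} and Proposition \ref{local}(2) would then give $0\geq\Ch(\chi)\geq(c-2C\ep')j(\chi)/N>0$. So that member is Chow stable. Together with the properness in Proposition \ref{local}(4), this proves the last assertion of the theorem.

Now let $d\le4$, and let $X$ be mild and K-polystable. We claim that $X$ is Chow polystable. The group $\aut^0(X)$ is reductive. It is a torus, because a smooth projective rational surface with a nontrivial $\SL(2)$-action has Picard number at most two. If the claim fails, Kempf's theorem (\cite{Kem}, or \cite[Theorem 2.2]{LLSW}) gives an $\aut^0(X)$-invariant $\chi$ with $\Ch(\chi)=0$ which is not a translate of a cocharacter of $\aut^0(X)$. Twisting by a rational cocharacter $\xi$ preserves $\Ch$, by Lemma \ref{char}. So we may assume $0<j(\chi)\le2\inf_\xi j(\chi+\xi)$. But $v'$ comes from a cocharacter, so $\psi$ is a twist of $\chi$ up to translation. This contradicts $j(\psi)\le\ep'j(\chi)$.

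Let $U$ be the space of mild surfaces of degree $d$ with a projective frame of $R_1$. It is smooth and irreducible, and $[U/\mathrm{PGL}(N)]=\cM_d^\circ$. The map $U\to Z_{d,k}$ is injective and birational, so it is an open immersion. We have shown that $U\subset Z_{d,k}^{ss}$, and that the closure of each orbit in $U$ contains a Chow polystable point of $U$.

The dominant map $U\to Z_{d,k}/\!/\SL(N)$ factors through the proper good moduli space of $\cM_d^\circ$, so it is surjective. Therefore $U$ contains every closed orbit of $Z_{d,k}^{ss}$. Being open and invariant, it equals $Z_{d,k}^{ss}$. The remaining assertions follow from Proposition \ref{local}(4) and its proof.
\end{proof}

\section{The key estimate.}

Normalize $\chi_{\max}=0$, and put
\[
\delta(\lam)=\big(N-h(\lam)\big)-\tfrac12\big(L^2-P_\lam^2\big).
\]
By \eqref{crude} we have $\delta\geq-Ck$. We estimate $\int\delta$ separately over the range where $F^\lam$ has small codimension and over the rest.

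\subsection{Small codimension}

\begin{prop}\label{tail}
There is an absolute constant $\eta_0>0$ such that, for large $k$, every filtration with $N-h(0)\le\eta_0k^2$ satisfies
\[
\int\delta\geq\frac2k\int(N-h)+c\int m(M_\lam).
\]
\end{prop}
\begin{proof}
Let $X'\to X$ extract one curve $E_i$ over each non-Du Val point $p_i$, namely the first curve of its chain $[4]$, $[3,3]$ or $[5,2]$. Then $X'$ has only Du Val and $\frac13(1,1)$ points. Its log discrepancies satisfy $A'_E\geq\max\{\frac23,A_E\}$.

Fix a small absolute $a>0$, and consider $L'=L-\sum n_iE_i$, where the $n_i\in[ak,4ak]$ are multiples of $6$. By boundedness, for large $k$ every such $L'$ is very ample and has no higher cohomology. Moreover $L'^2\geq\frac12L^2$, $-K_{X'}\cdot L'\geq ck$, and $CL'/k-K_{X'}$ is nef. We will choose $n_i\in[ak,2ak]$ in Step 2.

{\em Step 1, the subspace $H^0(X',L')$.} Give this subspace the induced filtration, and mark its data with primes. Put $B=L'-M'_\lam$ and $e=L'^2-M'^2_\lam$. By \eqref{crude} we have $e\le3\eta_0k^2$. The Hodge index theorem gives $B\cdot M'_\lam\geq e/3$. Hence Lemma \ref{small} yields
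\[
H:=\sum_{m'_E>0}A'_E\,E\cdot M'_\lam\geq c\sqrt e .
\]
We also have $\Sigma'\le\frac32H$ and $K_{X'}\cdot B\le Ce/k$. Exceptional curves with $m'_E=0$ have degree zero on $M'_\lam$, so
\[
-K_Y\cdot M'_\lam=-K_{X'}\cdot L'+K_{X'}\cdot B+\Sigma'-H .
\]
For small $\eta_0$, \eqref{clifford} now gives
\[
g:=2(N'-h')-e+\tfrac12\Sigma'\geq\min\{\tfrac14H-Ce/k,\ ck\}\geq c\sqrt e .
\]
Thus $2(N'-h')\le g+e\le C\sqrt{\eta_0}\,kg$. By Lemma \ref{half},
\begin{equation}\label{outer}
\int\delta'\geq\frac12\int g\geq\frac{c}{\sqrt{\eta_0}\,k}\int(N'-h').
\end{equation}

{\em Step 2, the jets at $p_i$.} We treat the points in order. Write $\widehat{\mathcal O}_{p_i}=\CC[[\sigma\cap\ZZ^2]]$, and let $|x|$ be the order of the monomial $x$ along $E_i$. Refine this order to a rank two monomial valuation. Consider the graded series of sections in $R_q$ with order at least $qn_l$ along $E_l$ for all $l<i$.

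By the vanishing of cohomology above, each lattice point $x\in\sigma$ with $|x|<3ak$ is the value of a section of degree one in this series. Let $\chi(x)$ be the largest weight of such a section. Let $G$ be the concave transform \cite{BC} of the filtered series. It is concave on this triangle, and $\chi(x)\le G(x)\le0$. Counting leading monomials, in degree one and asymptotically, gives
\begin{gather*}
\int(N-h)=\int(N'-h')+\sum_i\sum_{|x|<n_i}|\chi(x)|,\\
\int\delta\geq\int\delta'+\sum_i\Delta_i,\qquad
\Delta_i:=\int_{|x|<n_i}G\,dx-\sum_{|x|<n_i}\chi(x).
\end{gather*}

The Hilbert basis divides $\sigma$ into four or five unimodular cones. Give each its standard triangulation, as in \cite[Section 3]{LLSW}. Interior lattice points lie on six triangles. Lattice points of $\partial\sigma$, including the origin, lie on at most five. The integral of $G$ over a triangle is at least $\frac16$ of the sum of its values at the vertices. Since $G\le0$, covering $\{|x|<n_i\}$ by triangles gives
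\begin{equation}\label{trap}
\Delta_i\geq\sum_{|x|<n_i}(G-\chi)+\frac16\sum_{x\in\partial\sigma,\ |x|\le n_i+C}|G|-\sum_{n_i\le|x|\le n_i+C}|\chi| .
\end{equation}
By averaging, choose $n_i$ so that the last sum is at most $\frac Ck\int(N-h)$.

The convex set $\{G=0\}$ contains all but $\eta_0k^2$ lattice points of the triangle. By separation, a point outside this set with $|x|\le2ak$ is within $C\sqrt{\eta_0}\,k$ of $\partial\sigma$. So each line $|x|=l<n_i$ has at most $C\sqrt{\eta_0}\,k$ lattice points with $G\ne0$. Each of them lies in the convex hull of the lattice points $x'\in\partial\sigma$ with $\big||x'|-l\big|\le C$. By concavity,
\[
\sum_{|x|<n_i}|G|\le C\sqrt{\eta_0}\,k\sum_{x\in\partial\sigma,\ |x|\le n_i+C}|G| .
\]
Also $\chi(x)<\lam$ whenever $|x|<m_{E_i}(\lam)$, and $m_{E_i}(\lam)<n_i$ by Lemma \ref{small}. Hence the sum of $|\chi|$ over $\partial\sigma\cap\{|x|<n_i\}$ is at least $c\int m_{E_i}$. Now \eqref{trap} gives
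\[
\Delta_i\geq\frac{c}{\sqrt{\eta_0}\,k}\sum_{|x|<n_i}|\chi|+c\int m_{E_i}-\frac Ck\int(N-h).
\]
Nefness of $M_\lam$ implies $m(M_\lam)\le6\sum m_{E_i}(\lam)$. Sum over $i$, add \eqref{outer}, and take $\eta_0$ small.
\end{proof}

\subsection{The remaining range}
If $\bJ(\chi)=0$, Theorem \ref{key} is trivial. From now on we scale $\chi$ so that $\bJ(\chi)=1$. Put $u=P_\lam^2/L^2$. Then
\begin{equation}\label{norm}
\int(1-u)=1,\qquad -1\le\mu\le0,\qquad N\,\Ch(\chi)=\int\delta-\tfrac12kd-1 .
\end{equation}
In particular $1-u(\lam)\le1/|\lam|$. So $u(-2)\geq\frac12$, and concavity of $P_\lam$ gives $u(\lam)\geq\lam^2/8$ on $[-2,0]$. By Lemma \ref{small},
\begin{equation}\label{decay}
b_E(\lam)\le CkA_E/\sqrt{|\lam|}.
\end{equation}
Let a dot denote $d/d\lam$, and define
\[
\Phi(\lam)=2h(\lam)-P_\lam^2=kd+2-2\delta(\lam),\qquad Q_\lam=P_\lam+(\mu-\lam)\dot P_\lam .
\]
We have $\Phi\le Ck$. By concavity $Q_\lam\geq P_\mu$, so $Q_\lam$ is pseudoeffective.

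Fix $\Lambda\geq1$ and a small $\theta>0$. For $\lam\le-\theta$, concavity shows that $|L\cdot\dot P_\lam|$ and $|P_\lam\cdot\dot P_\lam|$ are at most $L^2/\theta$. It also shows that $\frac{d}{d\lam}(P_\lam\cdot\dot P_\lam)\le\dot P_\lam^2$ as distributions. Therefore $\int_{-\Lambda}^{-\theta}\|\dot P_\lam\|^2\le C_{\Lambda,\theta}k^2$. After removing from $[-\Lambda,0]$ a set of measure at most $3\theta$, we are left with points $\lam\le-2\theta$ at which $P_\lam$ is differentiable and $\|Q_\lam\|\le C_{\Lambda,\theta}k$. Call these points {\em regular}.

\begin{lemm}\label{window}
Fix $0<\eta<1$ and put $\tau=k^{-7/8}$. If $\lam_*$ is regular and $I=[\lam_*,\lam_*+\tau]$, then
\[
\frac1\tau\int_I\Phi\le\frac1k\,Q_{\lam_*}\cdot P_{\lam_*}+C\sqrt\eta\,k+\frac{\sqrt\eta}{\tau}\int_I\Sigma+o(k).
\]
\end{lemm}

Here and in the proof, $O(\cdot)$ and $o(\cdot)$ may depend on $\Lambda,\theta,\eta$, but not on $X,\chi,\lam_*$.

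\begin{proof}
Write $P=P_{\lam_*}$ and $Q=Q_{\lam_*}$. For $\lam\in I$ we have $P^2-P_\lam^2=O(k^{9/8})$. If $\{\Phi>4\}\cap I$ has measure at most $\sqrt\eta\,\tau$, the lemma follows from $\Phi\le Ck$. So we may fix $\lam_1\in I$ with
\begin{equation}\label{lam1}
\Phi(\lam_1)>4,\qquad \eta\,\Sigma(\lam_1)\le\frac{\sqrt\eta}\tau\int_I\Sigma .
\end{equation}

{\em Step 1, a decomposition of $-K_Y$.} Write $Q=L-k\sum c_EE$, so that $kc_E\le b_E(\mu)$. Put $Q_\eta=(1-\eta)Q+\eta L$. Then
\begin{equation}\label{dec}
-K_Y\equiv\tfrac1kQ_\eta+\sum d_EE,\qquad d_E=1-A_E+(1-\eta)c_E\le1-\eta A_E .
\end{equation}
By \eqref{compl}, $(X,(1-\eta)\Gamma)$ is an $\frac\eta3$-lc log Fano pair. Let $Y_1\to X$ extract its exceptional divisors of log discrepancy at most one. The surface $Y_1$ is smooth and carries every $E$ with $d_E>0$. By Alexeev's boundedness of $\frac\eta3$-lc weak log Del Pezzo surfaces \cite{Ale}, its Picard number is $O(1)$ and its curves have self-intersection at least $-O(1)$. We may assume that $Y$ dominates $Y_1$. Let $\hat E$ denote the total transform from $Y_1$.

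Let $\kappa>0$. Call a divisor $E$ with $d_E>0$ {\em fast} if $\dot b_E(\lam_*)\geq\kappa k$, and {\em slow} otherwise. In both cases $A_E<1/\eta$. For slow $E$, convexity and \eqref{decay} at $\lam_*-\kappa^{-1/2}$ give
\[
b_E(\lam_*)\le(C\kappa^{1/4}/\eta+\sqrt\kappa)\,k,\qquad kc_E\le b_E(\lam_*)+\Lambda\kappa k .
\]
For exceptional $E$ we also have $\hat E\cdot P\le-\hat E^2\,b_E(\lam_*)$. So we can fix $\kappa=\kappa(\Lambda,\eta)$ such that $d_E\le\eta$ for all slow $E$, and $\sum\hat E\cdot P\le\eta k$, summed over the slow exceptional $E$.

A fast divisor has $b_E(0)\geq\kappa\theta k$, while $\sum b_E(0)\,L\cdot E\le L^2$. Hence there are $O(1)$ fast divisors $E_i$, and $\|\hat E_i\|=O(1)$. Write $b_i=b_{E_i}$. Its slope on $I$ lies between $\kappa k$ and $O(k)$. For $\lam\in I$ set
\[
n_i=\lceil b_i(\lam_*)+k^{1/4}\rceil,\qquad D_\lam=P_\lam-\sum(n_i-b_i(\lam))E_i .
\]
Thus $n_i-b_i(\lam)\sim k^{1/4}$. Blow up $Y$ so that the moving parts $\tilde M_\lam$ of the systems $|\lfloor D_\lam\rfloor|$ are free. This changes neither the fast and slow divisors nor the function $\Sigma$.

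{\em Step 2, the slow divisors.} We construct $W\geq\sum_{\rm slow}d_EE$ with
\begin{equation}\label{W}
\|W\|=O(1),\qquad W\cdot P\le C\eta k+\eta\,\Sigma(\lam_1)+o(k).
\end{equation}
The slow exceptional divisors contribute $\sum\hat E$ to $W$. Let $\Gamma_s=\sum d_EE$, summed over the other slow divisors. Its image on $X$ is at most $\Gamma$, so it has bounded degree.

Factor $Y\to Y_0$ into blow-ups of points $p$, with total exceptional divisors $e_p$. Let $\nu_p$ be the multiplicity at $p$ of the strict transform of $\Gamma_s$. Blow up only the points with $\nu_p>2\eta$, and let $\Gamma'$ be the pull-back to $Y$ of the strict transform on that surface. In the next formulas the sums run over these points. The Hodge index theorem on $Y_0$ gives $\Gamma'^2\le C-\sum\nu_p^2$. Adjunction for each component, together with $d_E\le\eta$, gives
\[
\Gamma'^2\geq-C-\eta\sum\nu_p\geq-C-\tfrac12\sum\nu_p^2 .
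\]
Hence $\sum\nu_p^2\le C$ and $\|\Gamma'\|\le C$. We add $\Gamma'$ to $W$.

Put $M=M_{\lam_1}$. Since $\Phi(\lam_1)>4$, Lemma \ref{cliff} shows that $P_{\lam_1}^2-M^2\le Ck$ and $K_Y\cdot M<0$. By \eqref{crude}, the sum of all the $e_p\cdot M$ is $(K_Y-K_{Y_0})\cdot M\le Ck$. Therefore
\[
\Gamma'\cdot M=\Gamma_s\cdot M+\sum_{\nu_p\le2\eta}\nu_p\,e_p\cdot M\le\eta\,\Sigma(\lam_1)+C\eta k .
\]
Here we used that each component of $\Gamma_s$ has $c_E>0$, hence $m_E>0$ on $I$. Since $\|P-M\|=o(k)$ by \eqref{hodge}, this proves \eqref{W}.

{\em Step 3, slicing along the fast divisors.} Fix $\lam\in I$. For $\bt=(t_i)$ with $t_i\geq b_i(\lam)$, let $P(\bt)$ be the positive part of $P_\lam-\sum(t_i-b_i(\lam))E_i$. Put $e(\bt)=P_\lam^2-P(\bt)^2$. On the big range $\partial e/\partial t_i=2E_i\cdot P(\bt)$ \cite{LM}.

Let $P_i(t)$ be the positive part of $P_\lam-(t-b_i(\lam))E_i$, and put $\ell_i(\lam,t)=E_i\cdot P_i(t)$. Regard the sections of $qP_\lam$ as sections of $qL$. By \cite[Theorem 6.4]{LM}, $\ell_i(\lam,t)$ is the length of the slice $\{\ord_{E_i}=t\}$ of their Okounkov body. It is therefore concave on its support, and we extend it by zero. This body lies in that of $L$, which has area $\frac12L^2$ and width at least $\kappa\theta k$. Hence $\ell_i=O(k)$. Comparing areas, the support of $\ell_i(\lam,\cdot)$ has length at least $k/O(1)$.

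We claim that
\begin{equation}\label{indep}
\ell_i(\lam,t_i)-O(k^{5/8})\le E_i\cdot P(\bt)\le\ell_i(\lam,t_i),
\end{equation}
where for the lower bound we assume $e(\bt)=O(k^{5/4})$.

Suppose first that $E_i\cdot P(\bt)>0$. Then $Z=P_i(t_i)-P(\bt)$ is effective and does not contain $E_i$, which gives the upper bound. Let $Z_1$ be the pull-back of the push-forward of $Z$ to $Y_1$. The divisor $P_i(t_i)-Z_1$ is nef over $Y_1$ and has the same push-forward as $P(\bt)$. So the coefficientwise maximum of these two divisors is nef. It is at most $P_\lam-\sum(t_l-b_l(\lam))E_l$, so by maximality of the positive part it equals $P(\bt)$. Thus $Z\le Z_1$, and by \eqref{hodge},
\[
E_i\cdot Z\le E_i\cdot Z_1=\hat E_i\cdot Z=O\big(\sqrt{e(\bt)}\big).
\]
This is the lower bound. If $E_i\cdot P(\bt)=0$, it follows by continuity as the other coordinates decrease to $b_l(\lam)$. This proves \eqref{indep}.

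The upper bound gives $P_\lam^2-\vol(D_\lam)=O(k^{5/4})$. Integrating the lower bound then gives
\begin{equation}\label{volslice}
P_\lam^2\geq\vol(D_\lam)+2\sum_i\int_{-\infty}^{n_i}\ell_i(\lam,t)\,dt-O(k^{7/8}).
\end{equation}
Counting lattice points in the slices gives
\begin{equation}\label{hslice}
h(\lam)\le h^0(\lfloor D_\lam\rfloor)+\sum_i\sum_{t\in\ZZ,\ t<n_i}\ell_i(\lam,t)+O(k^{1/4}).
\end{equation}

{\em Step 4, Clifford's theorem for $D_\lam$.} We claim that
\begin{equation}\label{cl2}
2h^0(\lfloor D_\lam\rfloor)\le\vol(D_\lam)+\big(\tfrac1kQ_\eta+W\big)\cdot P+\sum_i\ell_i(\lam,n_i)+o(k).
\end{equation}
We may assume that the left side exceeds $\vol(D_\lam)$. Then $\tilde M=\tilde M_\lam$ satisfies $0\le\vol(D_\lam)-\tilde M^2\le Ck$ by \eqref{crude}, so $\|P-\tilde M\|=o(k)$. By \eqref{clifford} and \eqref{dec},
\[
2h^0(\tilde M)\le\tilde M^2+4+\big(\tfrac1kQ_\eta+W+\textstyle\sum E_i\big)\cdot\tilde M .
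\]
The class $\frac1kQ_\eta+W$ has norm $O(1)$, so it remains to bound $E_i\cdot\tilde M$.

Let $r\geq n_i$ be the coefficient of $E_i$ in $L-\tilde M$. Then $P_i(r)-\tilde M$ is effective and does not contain $E_i$, so $E_i\cdot\tilde M\le\ell_i(\lam,r)$. If $r-n_i\le k^{1/8}$, concavity gives
\[
\ell_i(\lam,r)\le\frac{r-b_i(\lam)}{n_i-b_i(\lam)}\,\ell_i(\lam,n_i)=\ell_i(\lam,n_i)+o(k).
\]
If $r-n_i>k^{1/8}$, then \eqref{indep} and concavity give
\[
Ck\geq\vol(D_\lam)-\vol\big(D_\lam-(r-n_i)E_i\big)\geq(r-n_i)\big(\ell_i(\lam,r)-O(k^{5/8})\big),
\]
so $\ell_i(\lam,r)=o(k)$. This proves \eqref{cl2}.

{\em Step 5, the trapezoid rule.} Put $f_i(t)=\int_I\ell_i(\lam,t)\,d\lam$ and $a_i=b_i(\lam_*)$. The $f_i(t)$ are the areas of parallel slices of a three-dimensional convex body. By Brunn--Minkowski, $\phi=\sqrt{f_i}$ is concave on its support. This support starts at $a_i$ and has length at least $k/O(1)$. We have $f_i=O(k\tau)$. Because $E_i$ is fast, we also have $f_i(t)=O(t-a_i)$.

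It follows that the increments $\phi(t+1)-\phi(t)$, for integers $a_i\le t<n_i$, are $O(1)$, and that their absolute values have sum $O(\sqrt{k\tau})$. Concavity of $\phi$ gives
\[
\tfrac12\big(f_i(t)+f_i(t+1)\big)-\int_t^{t+1}f_i\le\tfrac16\big(\phi(t+1)-\phi(t)\big)^2 .
\]
Since $k\tau\to\infty$, summing yields
\[
\sum_{t\in\ZZ,\ t<n_i}f_i(t)+\tfrac12f_i(n_i)\le\int_{-\infty}^{n_i}f_i+o(k\tau).
\]
Now combine \eqref{volslice}, \eqref{hslice} and \eqref{cl2}, and integrate over $I$. By the last inequality the terms involving $\ell_i$ contribute at most $o(k\tau)$. Hence
\[
\frac1\tau\int_I\Phi\le\big(\tfrac1kQ_\eta+W\big)\cdot P+o(k).
\]
The lemma follows from \eqref{W}, \eqref{lam1} and $Q_\eta\cdot P\le Q\cdot P+\eta L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
By \eqref{norm} it suffices, after rescaling $\ep$, to prove
\begin{equation}\label{goal}
\int\delta\geq\tfrac14kd\,(3+\mu-4\ep).
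\end{equation}
We may assume $\int\delta\le kd$. Then $\int(N-h)\le2N$, so $N-h(-\Lambda)\le\eta_0k^2$ once $\Lambda$ exceeds an absolute integer $\Lambda_0$. Since $\int(1-u)=1$, we can choose $\Lambda=2^l\Lambda_0$ with $1\le l\le\lceil2/\ep\rceil$ such that $\Lambda(1-u(-\Lambda))\le\ep$.

Apply Proposition \ref{tail} to $\min\{\chi+\Lambda,0\}$. Up to translation, this filtration has the same subspaces as $\chi$ for $\lam\le-\Lambda$, and no larger volumes. The proposition gives in particular $\int_{-\infty}^{-\Lambda}(N-h)\geq\frac12L^2\int_{-\infty}^{-\Lambda}(1-u)$, and hence
\begin{equation}\label{t2}
\int_{-\infty}^{-\Lambda}\delta\geq kd\int_{-\infty}^{-\Lambda}(1-u)+c\int_{-\infty}^{-\Lambda}m(M_\lam).
\end{equation}
The left side is at most $C\Lambda k$, because $\delta\geq-Ck$. Now
\[
P_\lam^2-M_\lam^2=2\delta+(2h-M_\lam^2-kd-2).
\]
By Lemma \ref{cliff} the bracket is at most $5m(M_\lam)$ for $\lam\le-\Lambda$, and at most $Ck$ everywhere. So Lemma \ref{half} gives $\int\Sigma\le C\Lambda k$.

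Integrate Lemma \ref{window} over the regular points. Since $\Phi\le Ck$ and $Q_\lam\cdot P_\lam\geq0$, we get
\[
\int_{-\Lambda}^0\Phi\le\frac1k\int_{-\Lambda}^0Q_\lam\cdot P_\lam+C(\theta+\sqrt\eta\,\Lambda)k+o(k).
\]
Choose $\theta$ and $\eta$ small, and then $k$ large, so that the error is at most $\ep kd$. We have $Q_\lam\cdot P_\lam=k^2d\,(u+\frac12(\mu-\lam)\dot u)$. Integration by parts, with $\mu\le0$, gives
\[
\frac2{kd}\int_{-\Lambda}^0\delta\geq\int_{-\Lambda}^0\Big(1-u-\tfrac12(\mu-\lam)\dot u\Big)-\ep
\geq\frac32\int_{-\Lambda}^0(1-u)+\frac\mu2-2\ep .
\]
Together with \eqref{t2} and $\int(1-u)=1$, this proves \eqref{goal}.
\end{proof}

\section{$\dim\geq3$.}

Let $n\geq3$, and let $q$ be a general quadratic form in $n+1$ variables. Put $f=\sum_{i=0}^nx_i^n$ and $g=q(x_0^n,\dots,x_n^n)$, and consider the $\QQ$-Gorenstein family
\[
X_t=\{f=t(y+z),\ yz=g\}\subset\PP(1^{n+1},n,n),\qquad -K_{X_t}=\mathcal O(1).
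\]
For $t\ne0$ it is the double cover of $\PP^n$ branched along $f^2=4t^2g$. The variety $X_0$ is an analogue of the degree two surfaces with two $\frac14(1,1)$ points in \cite{OSS}. Related complete intersections occur as limits of quartic threefolds \cite{ACKLP}.

\begin{lemm}\label{ps}
For small $t\ne0$, $X_t$ is smooth and K-stable. The variety $X_0$ is K-polystable.
\end{lemm}
\begin{proof}
The map $u_i=x_i^n$ presents $X_t$ as a Galois cover of the smooth quadric
\[
W_t=\{\textstyle\sum u_i=t(y+z),\ yz=q(u)\},
\]
branched to order $n$ along the hyperplane sections $H_i=\{u_i=0\}$. By \cite{LZ,Zhu}, K-stability and K-polystability of $X_t$ follow from the same properties of $(W_t,\Delta)$, where $\Delta=(1-\frac1n)\sum H_i$. Put $\Gamma=\frac n{n+1}\sum H_i\sim_\QQ-K_{W_t}$. Then $\Delta=(1-n^{-2})\Gamma$, so $\beta=A-S$ satisfies
\[
\beta_{W_t,\Delta}=n^{-2}\beta_{W_t}+(1-n^{-2})A_{W_t,\Gamma}.
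\]
Here $\beta_{W_t}\geq0$, because a smooth quadric is K\"ahler--Einstein.

For small $t\neq0$ the divisor $\sum H_i$ has simple normal crossings. So $X_t$ is smooth, $(W_t,\Gamma)$ is klt, and $\beta_{W_t,\Delta}>0$.

For $t=0$ it has simple normal crossings except at the two points $u=0$, where it consists of $n+1$ general hyperplanes through the origin of $\CC^n$. Thus $(W_0,\Gamma)$ is lc, and its only lc places are the exceptional divisors of the blow-ups of these two points. Both come from the action $(y,z)\mapsto(sy,s^{-1}z)$, which preserves $\Delta$. Hence $(W_0,\Delta)$ is K-polystable.
\end{proof}

\begin{lemm}\label{mult}
Every $\QQ$-Fano variety $Y$ which specially degenerates to $X_0$ has a point of multiplicity $n^n$.
\end{lemm}
\begin{proof}
A one-parameter subgroup of $\aut(X_0)$ acts trivially on the anticanonical image $\{f=0\}\subset\PP^n$, since $n\geq3$. It also fixes the two singular points. So, after normalizing, it has weights $(0;a,-a)$ on $(x;y,z)$, and by symmetry we may assume $a\geq0$.

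The anticanonical ring of $Y$ has a filtration whose graded ring is $\CC[x,y,z]/(f,yz-g)$ with such weights. Lift the generators. The two relations then acquire terms of positive weight, which are divisible by $y$. After a change of $z$ we get
\[
Y=\{f+\alpha y=0,\ yz=g\}\quad\text{for some }\alpha\in\CC .
\]
At the point $x=y=0$ this is the quotient of $\{f+\alpha g=0\}\subset\CC^{n+1}$ by the scalar action of $\mu_n$. Its tangent cone is the $n$-th Veronese ring of $\CC[x]/(f)$, which has multiplicity $n\cdot n^{n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
By Lemma \ref{ps}, the fibers $X_t$ over a punctured neighborhood of $0$ are K\"ahler--Einstein manifolds. Suppose that, after a base change, this anticanonically polarized family has a flat extension $(\cY,\cL)$ whose special fiber is asymptotically Chow semistable. After a further base change we may take the base to be a smooth projective curve, and all other fibers to be $\QQ$-Fano \cite{LX}.

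By \cite[Section 2.3]{WX}, $\cY$ is normal and minimizes the Donaldson--Futaki invariant among all families which agree with it off the special fiber. The same holds after any finite base change. By \cite[Theorem 1]{LX}, a base change followed by such a modification strictly lowers this invariant, divided by the degree of the base change, unless $(\cY,\cL)$ is an anticanonically polarized $\QQ$-Gorenstein family of $\QQ$-Fano varieties. So it is such a family.

Its special fiber $Y$ is K-semistable, since it is asymptotically Chow semistable \cite{RT}. By uniqueness of K-polystable limits \cite{BX,LWX2} and Lemma \ref{ps}, $Y$ specially degenerates to $X_0$. So $Y$ has a point of multiplicity $n^n$, by Lemma \ref{mult}. But an asymptotically Chow semistable $n$-fold has multiplicity at most $(n+1)!$ at every point \cite[Proposition 3.12]{Mum}. Since $n^n>(n+1)!$ for $n\geq3$, this is a contradiction.
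\end{proof}

\begin{rema}
For $n=3$ the family consists of sextic double solids, and the inequality reads $27>24$. For $n=2$ the same equations produce $\frac14(1,1)$ points, of multiplicity $4<6$. These are the only non-Gorenstein singularities of the semistable surfaces in Theorem \ref{main}.
\end{rema}

\end{document}
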